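\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bd}[1]{\boldsymbol{#1}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Soliton resolution for fourth order field models]{Soliton resolution in the energy space for generic multi-component fourth order $\phi^4$ models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The kink of the fourth order $\phi^4$ model, or wave Cahn-Hilliard equation, is known to attract its small perturbations. We treat data of arbitrary size, for fields with $n\geq2$ components. For a dense $G_\delta$ set of multi-well potentials, every finite energy solution splits, along a set of times of density one, into decoupled kinks and solitary waves plus a remainder that vanishes uniformly on the whole line. Around each wave the convergence holds in the energy norm. No smallness, symmetry, decay or spectral hypothesis is made. The one-component case remains open.
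\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting}
This paper concerns the long time behavior of large solutions of
\begin{equation}\label{eq:main}
\partial_t^2\phi+\partial_x^2\left(\partial_x^2\phi-\nabla W(\phi)\right)=0,\qquad (t,x)\in\R^2,\quad \phi(t,x)\in\R^n .
\end{equation}
For $n=1$ and $W=\frac14(\phi^2-1)^2$ this is the fourth order $\phi^4$ model, a Hamiltonian analogue of the Cahn-Hilliard equation. Maul\'en and Mu\~noz \cite{MM} proved that its kink $\tanh(x/\sqrt2)$ is orbitally stable and attracts, locally in space, all nearby solutions in the energy space. The case $n\geq2$ describes media with several order parameters. Its kinks are those of multi-component scalar field theories, see e.g. \cite{AI}.

Behind any such stability theorem lies a global question, the soliton resolution conjecture: are kinks and solitary waves the only coherent structures that survive, whatever the size of the data? We answer it for $n\geq2$ and generic $W$, outside a set of times of density zero.

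\medskip

As in \cite{Lin,MM}, we write \eqref{eq:main} as a system for $\bd\phi=(\phi,v)$:
\begin{equation}\label{eq:syst}
\partial_t\phi=\partial_xv,\qquad \partial_tv=\partial_x\left(-\partial_x^2\phi+\nabla W(\phi)\right).
\end{equation}
Its energy is
\[
\E[\bd\phi]=\int_\R\Big(\frac12|v|^2+\frac12|\partial_x\phi|^2+W(\phi)\Big)dx .
\]
Fix a finite nonempty set of vacua $\V\subset\R^n$, and put $d(y)=\operatorname{dist}(y,\V)$. Let $\W$ be the set of $W\in C^2(\R^n)$ such that
\[
W=0\ \text{ and }\ \nabla^2W>0\ \text{ on }\V,\qquad W>0\ \text{ on }\R^n\setminus\V,\qquad \liminf_{|y|\to\infty}W(y)>0,
\]
with the topology of uniform convergence of derivatives up to order two. For $\eta>0$ smaller than a quarter of the distance between any two vacua, let $\W_\eta$ be the set of smooth $W\in\W$ that are quadratic on each ball $|y-a|\leq\eta$, $a\in\V$. On $\W_\eta$ we use uniform convergence of each derivative. Both $\W$ and $\W_\eta$ are open subsets of complete metric spaces, hence Baire spaces. Cutting off near the vacua and smoothing elsewhere shows that $\bigcup_\eta\W_\eta$ is dense in $\W$.

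A \emph{traveling wave} is a finite energy solution $\bd Q(x-ct)$ of \eqref{eq:syst}. With $a=Q(-\infty)\in\V$, this means
\begin{equation}\label{eq:tw}
\bd Q=\big(Q,-c(Q-a)\big),\qquad Q''=\nabla W(Q)-c^2(Q-a).
\end{equation}
The vacua count as traveling waves. A nonconstant wave is a \emph{kink} if $Q(+\infty)\neq a$, which forces $c=0$, and a \emph{solitary wave} otherwise.

\subsection{Main results}
Every finite energy datum generates a unique global solution (Lemma \ref{lem:wp}). Our first result describes all of them.

\begin{thm}[Soliton resolution]\label{thm:main}
Let $n\geq2$. There is a dense $G_\delta$ set $\G\subset\W$, whose intersection with each $\W_\eta$ is a dense $G_\delta$ subset of $\W_\eta$, with the following property. Let $W\in\G$, let $\bd\phi$ be any finite energy solution of \eqref{eq:syst}, and let $a=\phi(0,-\infty)$. Then there is a set $\mathcal T\subset[0,\infty)$ with
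\[
\lim_{T\to\infty}\frac1T\big|\mathcal T\cap[0,T]\big|=1
\]
such that every sequence $t_k\to\infty$ in $\mathcal T$ has a subsequence along which the following holds. There are $N\in\{0,1,\dots,\infty\}$, kinks or solitary waves $\bd Q_j$, and positions $x_{j,k}$, $1\leq j\leq N$, such that:
\begin{enumerate}[(i)]
\item $|x_{i,k}-x_{j,k}|\to\infty$ for $i\neq j$, and $\sum_j\E[\bd Q_j]\leq\E[\bd\phi]$;
\item $\bd\phi(t_k,\cdot+x_{j,k})\to\bd Q_j$ in $H^1(I)\times L^2(I)$, for every $j$ and every bounded interval $I$;
\item one has, with $J=N$ if $N$ is finite,
\[
\lim_{J\to N}\ \limsup_{k\to\infty}\Big\|\phi(t_k)-a-\sum_{j\leq J}\big(Q_j(\cdot-x_{j,k})-Q_j(-\infty)\big)\Big\|_{L^\infty(\R)}=0 .
\]
\end{enumerate}
\end{thm}

In particular, if the data connect two different vacua, then at least one kink emerges, however large the energy. The theorem covers the whole line, including the sonic and supersonic regions. The waves need not be stable or nondegenerate, and they may have internal modes.

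The resolution is also uniform over all data of bounded energy.

\begin{thm}[Uniform resolution]\label{thm:unif}
Let $n\geq2$, $W\in\G$ and $E,R>0$. Then
\[
\lim_{T\to\infty}\ \sup_{\E[\bd\phi]\leq E}\ \frac1T\int_0^T\sup_{x_0\in\R}\ \inf_{\bd Q}\|\phi(t,\cdot+x_0)-Q\|_{L^\infty(-R,R)}\,dt=0,
\]
where the infimum is over traveling waves of energy at most $E$.
\end{thm}

\begin{cor}[No breathers or wobbling kinks]\label{cor:breather}
Let $n\geq2$ and $W\in\G$. A finite energy solution such that $\phi(t+T,x)=\phi(t,x-L)$ for some $T>0$ and $L\in\R$ is a traveling wave.
\end{cor}

These results fall short of the full conjecture in three ways. First, the case $n=1$, and with it the exact model of \cite{MM}, is not covered. That model is the restriction of \eqref{eq:main} to the first axis when $W=\frac14(y_1^2-1)^2+\frac12y_2^2$, and our results apply to smooth potentials arbitrarily $C^2$-close to this one. Second, we do not exclude infinitely many increasingly rare episodes, such as collisions, that change the list of waves. Third, the proof gives no rate and does not decide whether a given $W$ belongs to $\G$.

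\subsection{Previous results}
The stability theory for \eqref{eq:main} and its relatives is perturbative. Besides \cite{MM}, we mention the orbital stability of good Boussinesq solitary waves by Bona and Sachs \cite{BS}. Asymptotic stability results for these waves are due to Maul\'en \cite{Mau}, to Maul\'en and Mu\~noz \cite{MM2}, and recently to Bae, Cuccagna, Del Santo and Maeda \cite{BCDM}. For second order kinks, see Kowalczyk, Martel and Mu\~noz \cite{KMM}, their work with Van Den Bosch \cite{KMMV}, and Chen, Li and Yang \cite{CLY}. For Cahn-Hilliard fronts, see Bricmont, Kupiainen and Taskinen \cite{BKT}. All these works start near one given wave, and use spectral or repulsivity properties of its linearization.

\medskip

For large data, soliton resolution is known for integrable equations such as KdV \cite{ES}, mKdV \cite{CL} and Benjamin-Ono \cite{GGM}. It is also known for energy-critical wave equations: along a sequence of times without symmetry \cite{DJKM}, and for all times in symmetric settings, see e.g. \cite{DKM,JL}. Tao \cite{Tao} constructed a compact attractor for NLS in high dimensions, without identifying its elements. Chatterjee \cite{Cha} proved a statistical form of the conjecture for discrete NLS using invariant measures.

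\medskip

Sigal \cite{Sig} and Soffer and Weinstein \cite{SW} showed, in perturbative settings, that radiation generically destroys oscillating bound states. Komech conjectured that for generic Hamiltonian equations with a symmetry group, the relative equilibria attract all finite energy solutions; see \cite{KK}. Theorem \ref{thm:main} is a time-averaged form of this conjecture for \eqref{eq:main} and the translation group.

\subsection{Idea of proofs}
We never linearize around a wave. Averaging a solution over space and over long time intervals, in the manner of Krylov and Bogolyubov, produces a translation invariant measure on the set of solutions. We call $W$ \emph{rigid} if all such measures live on traveling waves. Rigidity implies the theorems and is a $G_\delta$ condition. Only its density has to be proved, so we may work in $\W_\eta$, where the equation is linear near the vacua.

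\medskip

The mass transport principle (see \cite{LP}) shows that almost every solution sends no energy outside a large cone, in the spirit of the non-radiative solutions of \cite{DKM}. Such a solution is smooth for large $|x|$, with bounds that do not involve the high derivatives of $W$.

\medskip

The main step is to show that, generically, this exterior smoothness forces a traveling wave. By the argument of Fort's theorem \cite{Fort}, for generic $W$ each solution with these bounds persists under all small perturbations of $W$, including perturbations of finite smoothness. We test this with two of them.

The first is singular on a plane of codimension two; this is where $n\geq2$ is needed. If $(t,x)\mapsto\phi$ has rank two somewhere, the nonlinearity acquires point singularities in space-time. These radiate at all high frequencies, which contradicts the exterior bounds. Hence $\phi$ has rank at most one, and runs locally along a fixed curve in $\R^n$.

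The second is singular on a hyperplane. It makes a high derivative of the curve jump, by an amount that depends on $|\partial_x\phi|$. Since the curve does not depend on time, neither does $|\partial_x\phi|$ along a level line. The motion is then a translation, and unique continuation concludes.

\subsection*{Organization of this paper}
Section \ref{sec:pre} collects basic tools, and Section \ref{sec:meas} introduces stationary measures. Section \ref{sec:rad} proves exterior smoothness. Section \ref{sec:sing} studies the singular potentials, and Section \ref{sec:rig} proves generic rigidity. The main results are proved in Section \ref{sec:end}.

\section{Preliminaries}\label{sec:pre}

\subsection{Well-posedness and compactness}
Each $W\in\W$ satisfies $W\geq\kappa\min(d^2,1)$ for some $\kappa>0$. So if $\E[\bd\phi]\leq E$, then $\phi$ is bounded and has limits in $\V$ at $\pm\infty$, and
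\begin{equation}\label{eq:e}
C^{-1}\E[\bd\phi]\leq\int e\,dx\leq C\,\E[\bd\phi],\qquad e:=|v|^2+|\partial_x\phi|^2+d(\phi)^2 .
\end{equation}
Both $C$ and $\|\phi\|_{L^\infty}$ are bounded in terms of $E$, locally uniformly in $W$.

\begin{lem}\label{lem:wp}
Let $W\in\W$. Each finite energy datum generates a unique distributional solution of \eqref{eq:syst} on $\R^2$ with bounded energy. The energy is conserved, and $\bd\phi-\bd\phi(0)\in C(\R,H^1\times L^2)$.
\end{lem}

See Appendix \ref{app:wp} for the proof. Since $\phi$ determines $v$, we identify a solution with $\phi$. Let $\Sol(W,E)\subset C(\R^2,\R^n)$ be the set of solutions of energy at most $E$, with the topology of locally uniform convergence. It is invariant under the translations $\phi^{t,x}:=\phi(\cdot+t,\cdot+x)$.

\begin{lem}[Compactness]\label{lem:comp}
Let $W_k\to W$ in $\W$ and $\phi_k\in\Sol(W_k,E)$. Then a subsequence converges locally uniformly to some $\phi\in\Sol(W,E)$. Moreover $(\partial_x\phi_k,v_k)\to(\partial_x\phi,v)$ weakly in $L^2(\R)$ at each time, and strongly in $L^2_\loc(\R^2)$.
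\end{lem}

\begin{proof}
From $\partial_t\phi=\partial_xv$ and $\|f'\|_{L^\infty}\lesssim\|f\|_{L^2}^{1/4}\|f''\|_{L^2}^{3/4}$, every solution satisfies
\begin{equation}\label{eq:holder}
|\phi(t,x)-\phi(s,y)|\leq C_E\big(|t-s|^{1/4}+|x-y|^{1/2}\big).
\end{equation}
The function $Z=v+i\partial_x\phi$ solves $\partial_tZ=i\partial_x^2Z+\nabla^2W(\phi)\partial_x\phi$, and the last term is bounded in $L^\infty_tL^2_x$. So $Z$ is Lipschitz in time with values in $H^{-2}$. It is bounded in $L^2_{t,\loc}H^{1/2}_{x,\loc}$ by the smoothing estimate $\sup_x\||D|^{1/2}e^{it\partial_x^2}f\|_{L^2_t}\lesssim\|f\|_{L^2}$ of \cite{KPV}. The claim follows from the Arzel\`a-Ascoli and Aubin-Lions lemmas and the lower semicontinuity of the energy.
\end{proof}

The first integral $\frac12|Q'|^2=W(Q)-\frac{c^2}2|Q-a|^2$ of \eqref{eq:tw} bounds the speeds of nonconstant waves of energy at most $E$. Hence the traveling waves form a closed subset of $\Sol(W,E)$, and their profiles form a compact subset of $H^1_\loc\times L^2_\loc$.

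\subsection{The linear operator}
Set $P=\partial_t^2+\partial_x^4$, so that \eqref{eq:main} reads $P\phi=\partial_x^2\nabla W(\phi)$. We write $X=(t,x)$, with dual variable $\zeta=(\tau,\xi)$, and $\Lambda=(1+\xi^2+|\tau|)^{1/2}$.

\begin{lem}\label{lem:P}
Let $u,F_1,F_2,F_3\in L^2(\R^2)$ be supported in a fixed compact set, and suppose that $Pu=\partial_x^2F_1+\partial_tF_2+F_3$. Then, for $s\geq0$,
\begin{equation}\label{eq:gain}
\|u\|_{H^s}\lesssim\sum_i\big\|\langle\zeta\rangle^s\Lambda^{-1}\widehat F_i\big\|_{L^2}\lesssim\sum_i\|F_i\|_{H^{s-1/2}} .
\end{equation}
If moreover $F_2,F_3,F_1-F\in H^{3/2}$ for some compactly supported $F\in L^2$, then
\begin{equation}\label{eq:shell}
\int_1^\infty\tau^3\big|\widehat F(\tau,\sqrt\tau)\big|^2d\tau<\infty .
\end{equation}
\end{lem}

\begin{proof}
Let $\tilde P=(\sum_\alpha|\partial^\alpha_\zeta(\xi^4-\tau^2)|^2)^{1/2}$. By \cite[Theorems 10.2.1 and 10.3.2]{Hor}, one has $\|k\tilde P\hat u\|_{L^2}\lesssim\|k\widehat{Pu}\|_{L^2}$ for every temperate weight $k$ and all distributions $u$ supported in a fixed compact set. Separating the cases $|\tau|\leq2\xi^2$ and $|\tau|>2\xi^2$ gives $\tilde P\gtrsim\Lambda^3$. Take $k=\langle\zeta\rangle^s/\tilde P$ and use $\Lambda\gtrsim\langle\zeta\rangle^{1/2}$ to get \eqref{eq:gain}.

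Next, $\widehat{Pu}$ vanishes at $(\tau,\sqrt\tau)$, so $\widehat F_1=i\widehat F_2+\tau^{-1}\widehat F_3$ there. Every compactly supported function in $H^{3/2}$ satisfies \eqref{eq:shell}, by the Cauchy-Schwarz inequality in $x$ and Plancherel's theorem in $t$. Hence so does $F$.
\end{proof}

We also need a unique continuation property of classical type (cf. \cite{Isa}), proved in Appendix \ref{app:uc}.

\begin{lem}\label{lem:uc}
Let $J$ be an open interval and let $u\in C^\infty(J\times\R,\R^n)$ satisfy, locally, $|Pu|\lesssim|u|+|\partial_xu|+|\partial_x^2u|$. If $u=0$ on $J\times I$ for some nonempty open interval $I$, then $u\equiv0$.
\end{lem}

\section{Stationary measures}\label{sec:meas}

Put $\bar e(\phi)=\int_0^1e(0,x)\,dx$, and identify $\V$ with the set of constant solutions. A \emph{stationary measure} for $(W,E)$ is a Borel measure $\nu$ on $\Sol(W,E)\setminus\V$ that is invariant under all space-time translations and satisfies $\int\bar e\,d\nu\leq1$. Its total mass is in general infinite. We call $W$ \emph{rigid} if, for every $E$, all stationary measures are concentrated on traveling waves. We define
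\[
\G:=\{W\in\W:\ W\text{ is rigid}\}.
\]

Let $W_k\to W$. By Lemma \ref{lem:comp}, $\X=\Sol(W,E)\cup\bigcup_k\Sol(W_k,E)$ is compact and $\bar e$ is lower semicontinuous on it.

\begin{lem}\label{lem:vague}
Let $\nu_k$ be measures on $\Sol(W_k,E)\setminus\V$, invariant under space translations, with $\int\bar e(\phi^{t,0})\,d\nu_k\leq1$ for all $t$. Then a subsequence converges vaguely on $\X\setminus\V$ to a measure $\nu$ carried by $\Sol(W,E)$ and with the same properties. Moreover $\nu(F)\geq\limsup\nu_k(F)$ for every compact $F\subset\X\setminus\V$.
\end{lem}

\begin{proof}
By invariance, $\nu_k\{d(\phi(X))>\delta\}\leq\delta^{-2}$ for all $X$ and $\delta>0$. Every compact subset of $\X\setminus\V$ is covered by finitely many such open sets. So the $\nu_k$ are locally uniformly bounded, and a subsequence converges vaguely. A point outside $\Sol(W,E)$ has a neighborhood that meets only finitely many $\Sol(W_k,E)$. The remaining statements are standard properties of vague limits.
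\end{proof}

The same bound shows that stationary measures are $\sigma$-finite.

\begin{prop}\label{prop:Gdelta}
$\G$ is a $G_\delta$ subset of $\W$.
\end{prop}

\begin{proof}
Fix a metric for locally uniform convergence. Let $D(\phi)$ be the infimum over $c\in\R$ of the distance from $\phi$ to $(t,x)\mapsto\phi(0,x-ct)$. Then $D$ is upper semicontinuous. A solution with $D(\phi)=0$ is a traveling wave: this is clear if a minimizing sequence of speeds is bounded, and otherwise $\phi$ is constant.

The set $F_j=\{D(\phi)\geq1/j,\ d(\phi(0,0))\geq1/j\}$ is closed and contains no constant. By invariance, a stationary measure is concentrated on traveling waves if and only if it vanishes on every $F_j$. For integers $E,j,l\geq1$, Lemma \ref{lem:vague} shows that the potentials admitting a stationary measure with $\nu(F_j)\geq1/l$ form a closed set. The complement of $\G$ is the union of these sets.
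\end{proof}

\begin{prop}\label{prop:avg}
Let $W$ be rigid, and let $g\geq0$ be a continuous function on $\Sol(W,E)$ that vanishes on traveling waves. Then
\[
\lim_{T\to\infty}\ \sup_{\phi\in\Sol(W,E)}\frac1T\int_0^T\sup_{x\in\R}g(\phi^{t,x})\,dt=0 .
\]
\end{prop}

\begin{proof}
Otherwise there are $\epsilon>0$, $T_k\to\infty$ and $\phi_k$ such that $\sup_xg(\phi_k^{t,x})>\epsilon$ for a set of $t\in[0,T_k]$ of measure at least $\epsilon T_k$. The set $F=\{\phi^{0,h}:\ g(\phi)\geq\epsilon,\ |h|\leq1\}$ is compact and contains no traveling wave. With $C$ as in \eqref{eq:e}, put
\[
\nu_k=\frac1{CE\,T_k}\int_0^{T_k}\!\!\int_\R\delta_{\phi_k^{t,x}}\,dx\,dt .
\]
Then Lemma \ref{lem:vague} applies, and $\nu_k(F)\geq\epsilon/(CE)$.

If $f$ is continuous and compactly supported in $\Sol(W,E)\setminus\V$, then $\int|f(\phi^{t,x})|\,dx$ is bounded uniformly in $t$ and $\phi$, by \eqref{eq:e} and the covering argument above. So a fixed time translation changes $\int f\,d\nu_k$ by $O(1/T_k)$. The limit $\nu$ is therefore stationary, and $\nu(F)>0$. This contradicts rigidity.
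\end{proof}

Finally, let $\nu$ be stationary, $B$ an invariant Borel set, $Y\subset\R$ a Borel set, $s\in\R$ and $\delta>0$. Invariance and Tonelli's theorem give the mass transport identity
\begin{equation}\label{eq:mtp}
\int_{B\cap\{d(\phi(0,0))>\delta\}}\int_Y\bar e(\phi^{s,y})\,dy\,d\nu=\int_B\bar e(\phi)\,\big|\{y\in Y:\ d(\phi(-s,-y))>\delta\}\big|\,d\nu .
\end{equation}
The Lebesgue measure on the right is at most $CE\delta^{-2}$, and $\bar e$ is $\nu$-integrable. So dominated convergence applies to the right-hand side.

\section{Absence of radiation}\label{sec:rad}

From here until the end of Section \ref{sec:rig}, $\eta$ is fixed.

\subsection{The exterior problem}
Let $W\in\W_\eta$ and $\phi\in\Sol(W,E)$. Let $a=\phi(0,+\infty)$, and set
\[
w=\phi-a,\qquad A=\nabla^2W(a),\qquad \mathcal N=\nabla W(\phi)-Aw .
\]
Then $w$ and $\mathcal N$ are bounded, and $\mathcal N=0$ wherever $|w|\leq\eta$. Diagonalize $A$ in an orthonormal basis and consider one component, with eigenvalue $\alpha>0$. The functions $u_\pm=w\pm(\alpha-\partial_x^2)^{-1/2}v$ solve
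\[
\partial_tu_\pm=\pm i\omega(D)u_\pm\pm\partial_x(\alpha-\partial_x^2)^{-1/2}\mathcal N,\qquad \omega(\xi)=\xi\sqrt{\alpha+\xi^2}.
\]
Note that $\omega$ is smooth and $\omega'(\xi)\geq|\xi|$. For $p\in C_c^\infty(\R)$ and all $s,t$, Duhamel's formula reads
\begin{equation}\label{eq:duh}
p(D)u_\pm(t)=k^\pm_0(t-s)*w(s)+k^\pm_1(t-s)*v(s)+\int_s^tk^\pm_2(t-s')*\mathcal N(s')\,ds',
\end{equation}
where
\[
k_j^\pm(\sigma,x)=\int e^{i(x\xi\pm\sigma\omega(\xi))}q_j^\pm(\xi)p(\xi)\,d\xi
\]
and the $q_j^\pm$ are smooth symbols of order at most zero. The kernels are Schwartz functions of $x$, with $L^2$ norms independent of $\sigma$.

\begin{lem}[Confinement to a cone]\label{lem:cone}
There is $K=K(W,E)\geq1$ such that, for each $\phi\in\Sol(W,E)$ and some $R=R(\phi)$,
\[
|\phi(t,x)-\phi(0,\pm\infty)|\leq\eta\qquad\text{for }\ \pm x\geq R+K|t| .
\]
\end{lem}

\begin{proof}
By the reflection symmetries we may take the sign $+$ and $t\geq0$. Since $\partial_xw$ is bounded in $L^2$, we can fix a low frequency cutoff $p$, depending only on $E$ and $\eta$, with $|w-p(D)w|\leq\eta/4$. By nonstationary phase there is $K_0$ such that $|k_j^\pm(\sigma,x)|\lesssim\langle x\rangle^{-4}$ for $|x|\geq K_0|\sigma|$.

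Let $K\geq K_0$ and assume that the conclusion holds up to time $t$. Evaluate \eqref{eq:duh} with $s=0$ at a point $x\geq R+Kt$. On the support of $\mathcal N(s',y)$ one has $x-y\geq K(t-s')$, so the time integral is $O(1/K)$. Splitting the other two convolutions at $y=R/2$ bounds them by a constant times
\[
R^{-3}+\|(w,v)(0)\|_{L^2(y>R/2)} .
\]
Choosing first $K$ and then $R$ large, we get $|w(t,x)|\leq3\eta/4$. By \eqref{eq:holder}, a continuity argument in $t$ concludes.
\end{proof}

\begin{lem}[Exterior smoothness]\label{lem:ext}
With $K$ and $R$ as above, assume that
\begin{equation}\label{eq:nonrad}
\liminf_{s\to+\infty}\int_{|x|\geq3K|s|}e(s,x)\,dx=\liminf_{s\to-\infty}\int_{|x|\geq3K|s|}e(s,x)\,dx=0 .
\end{equation}
Then $|\nabla_{t,x}^k\phi|\leq C_k$ for $|t|\leq1$, $|x|\geq R+3K+1$ and all $k\geq1$. The constant $C_k$ depends only on $k$ and on an upper bound for
\begin{equation}\label{eq:data}
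E,\quad K,\quad\|\phi\|_{L^\infty},\quad\|\nabla W(\phi)\|_{L^\infty},\quad\max_{a\in\V}\big|\nabla^2W(a)^{\pm1}\big| .
\end{equation}
\end{lem}

\begin{proof}
We treat $x>0$. Let $p$ be a dyadic cutoff to $|\xi|\sim\lambda$, multiplied by a fixed symbol. Take $\lambda$ so large that $\omega'\geq6K$ on its support. If $\sigma\geq0$ and $x+3K\sigma\geq1$, then
\[
x+\sigma\omega'(\xi)\gtrsim(x+3K\sigma)+\lambda\sigma,\qquad|\sigma\omega^{(j)}(\xi)|\lesssim\sigma\lambda^{2-j}\quad(j\geq2).
\]
Repeated integration by parts gives, for every $M$,
\begin{equation}\label{eq:kernel}
|k_j^+(\sigma,x)|\lesssim_M\lambda^{-M}(x+3K\sigma+\sigma)^{-M}.
\end{equation}
If $|t|\leq1$, $x\geq R+3K+1$, $s\leq t$ and $y\leq R+3K|s|$, then $x-y+3K(t-s)\geq1$. By Lemma \ref{lem:cone} and \eqref{eq:kernel}, the time integral in \eqref{eq:duh} for $u_+$ is therefore $O(\lambda^{-M})$, uniformly in $s\leq t$.

In the two other terms, the region $y\leq R+3K|s|$ contributes $o(1)$ as $s\to-\infty$, again by \eqref{eq:kernel}. In the complementary region $|w|=d(\phi)$. Its contribution tends to zero along a sequence $s\to-\infty$, by \eqref{eq:nonrad} and the $L^2$ bound on the kernels. Thus $|p(D)u_+(t,x)|\lesssim_M\lambda^{-M}$. The same holds for $u_-$, by letting $s\to+\infty$.

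Summing over $\lambda$ and adding the low frequencies bounds all space derivatives of $w$ and $v$ in the stated region. There the equation is linear, and it bounds the time derivatives.
\end{proof}

For each integer $l\geq1$, let $C_{l,k}$ be constants that are valid in Lemma \ref{lem:ext} whenever the quantities \eqref{eq:data} are at most $l$. For any $W\in\W$ that is quadratic on the balls $|y-a|\leq\eta$, smooth or not, define
\[
\K_l(W)=\big\{\phi\in\Sol(W,l):\ d(\phi)\leq\eta\text{ and }|\nabla^k_{t,x}\phi|\leq C_{l,k}\text{ for all }k\geq1,\text{ when }|t|\leq1,\ |x|\geq l\big\}.
\]
It is essential that the $C_{l,k}$ do not depend on $W$.

\begin{prop}\label{prop:ae}
Let $W\in\W_\eta$ and let $\nu$ be a stationary measure. Then $\nu$-almost every $\phi$ with $d(\phi(0,0))>\eta$ belongs to $\K_l(W)$ for some $l$.
\end{prop}

\begin{proof}
Use \eqref{eq:mtp} with $B$ the whole space, $\delta=\eta$ and $Y=\{|y|\geq2K|s|\}$. By Lemma \ref{lem:cone}, the set on the right is empty once $K|s|\geq R(\phi)$. So both sides tend to zero as $|s|\to\infty$. Along suitable sequences $s\to\pm\infty$, the inner integral on the left then tends to zero for almost every such $\phi$. This gives \eqref{eq:nonrad}, and Lemma \ref{lem:ext} applies.
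\end{proof}

\subsection{Interior regularity}
Let $\Sigma=(-1,1)\times\R$. Fix $\vartheta\in C_c^\infty(\R)$ equal to $1$ on $[-l-1,l+1]$. For $\phi\in\K_l(W)$, $\chi\in C_c^\infty(-1,1)$, $j\geq0$ and $u=\partial_t^j\phi$, one has
\begin{equation}\label{eq:cut}
P\big(\chi(t)\vartheta(x)u\big)=\partial_x^2\big(\chi\vartheta\,\partial_t^j\nabla W(\phi)\big)+\partial_t(2\chi'\vartheta u)-\chi''\vartheta u+f .
\end{equation}
Here $f$ collects the terms in which $\vartheta$ is differentiated. They are supported where $|x|>l$, so $f\in C_c^\infty$, with bounds given by the $C_{l,k}$ and $W$ near $\V$.

\begin{lem}\label{lem:int}
If $\nabla W\in W^{m,\infty}_\loc$ for an integer $m\geq1$, then $\K_l(W)$ is bounded in $H^{m+1/2}_\loc(\Sigma)$. The bounds are uniform when $W$ varies in a small neighborhood in $\W$ and $\nabla W$ stays bounded in $W^{m,\infty}_\loc$.
\end{lem}

\begin{proof}
For $0\leq s\leq m$, composition with a $W^{m,\infty}_\loc$ function maps bounded sets of $H^s_\loc\cap L^\infty$ to bounded sets of $H^s_\loc$. This is the usual Moser estimate; see \cite[Chapter 5]{RS}. By \eqref{eq:cut} with $j=0$ and \eqref{eq:gain}, a bound for $\phi$ in $H^s_\loc$ gives one in $H^{s+1/2}_\loc$. Start from $s=0$ and iterate.
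\end{proof}

\section{Singular potentials}\label{sec:sing}

In this section $W\in\W_\eta$, $\beta\in C_c^\infty(\{d>\eta\})$, and $m\geq8$ is even. The number $\epsilon>0$ is small enough that the perturbed potentials belong to $\W$. We use any orthonormal coordinates $y=(y_1,\dots,y_n)$ on $\R^n$. Both potentials $\tilde W$ below have $\nabla\tilde W\in W^{m,\infty}_\loc$, so that
\begin{equation}\label{eq:reg}
\K_l(\tilde W)\subset H^{m+1/2}_\loc(\Sigma)\subset C^6(\Sigma).
\end{equation}

\subsection{Point singularities radiate}
Let $\pi y=(y_1,y_2)$.

\begin{prop}\label{prop:point}
Let $b\in\R^2$, $\tilde W=W+\epsilon\beta(y)|\pi y-b|^{m+1}$ and $\phi\in\K_l(\tilde W)$. Let $J$ be an open interval with $\bar J\subset(-1,1)$, and assume that $b$ is a regular value of $\pi\phi$ on $\bar J\times[-l,l]$. Then there is no point of $J\times\R$ at which $\pi\phi=b$ and $\beta(\phi)\neq0$.
\end{prop}

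\begin{proof}
Let $X_j=(t_j,x_j)$ be the finitely many points of $J\times[-l,l]$ at which $\pi\phi=b$, and let $L_j$ be the invertible differential of $\pi\phi$ at $X_j$. Recall that $\beta(\phi)=0$ for $|x|\geq l$. We work in $J\times\R$, and write $r$ for the distance to the set of the $X_j$.

\medskip
\noindent\emph{Step 1. Structure of the source.} Call a function \emph{mild} if it is locally Lipschitz, and $C^2$ away from the $X_j$ with second derivatives locally $O(1+1/r)$. Mild functions belong to $W^{2,4/3}_\loc\subset H^{3/2}_\loc$. Recall that $H^{3/2}(\R^2)$ is an algebra.

Put $u=\partial_t^m\phi$, which is in $H^{1/2}_\loc$ by \eqref{eq:reg}. By the chain rule,
\[
\partial_t^m\nabla\tilde W(\phi)=S+\nabla^2\tilde W(\phi)u+\mathcal R,\qquad S=(D^m\nabla\tilde W)(\phi)[\partial_t\phi,\dots,\partial_t\phi].
\]
Here $\mathcal R$ is a sum of products of factors $(D^i\nabla\tilde W)(\phi)$ and $\partial_t^i\phi$, with $i\leq m-1$. Factors of the first kind are mild, because $|\pi\phi-b|\sim r$ near each $X_j$. Factors of the second kind are in $H^{3/2}_\loc$ by \eqref{eq:reg}. So $\mathcal R\in H^{3/2}_\loc$.

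Let $g(y')=|y'|^{m+1}$ on $\R^2$, and define
\[
h_j(X)=\epsilon\beta(\phi(X_j))\,\pi^T\partial_t^m\big[(\nabla g)(L_jX)\big].
\]
This function is homogeneous of degree zero and smooth away from the origin. Let $\psi$ be a cutoff equal to $1$ near the origin, and put $S_0=\sum_j(\psi h_j)(X-X_j)$. Taylor expansion of $\phi$ and $\partial_t\phi$ at the $X_j$ shows that $S-S_0$ is mild. Therefore
\begin{equation}\label{eq:source}
\partial_t^m\nabla\tilde W(\phi)-S_0-\nabla^2\tilde W(\phi)u\in H^{3/2}_\loc .
\end{equation}
Since $m+1$ is odd, $\hat g$ is a nonzero multiple of $|\zeta|^{-m-3}$ away from the origin. Hence, for $\zeta\neq0$,
\[
\hat h_j(\zeta)=\kappa_j\,\beta(\phi(X_j))\,\tau^m\,\frac{\pi^TL_j^{-T}\zeta}{|L_j^{-T}\zeta|^{m+3}},\qquad\kappa_j\neq0 .
\]
This is homogeneous of degree $-2$. For $\chi\in C_c^\infty(J)$, the Fourier transform of $F=\chi\vartheta S_0$ satisfies, as $|\zeta|\to\infty$,
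\begin{equation}\label{eq:Fhat}
\widehat F(\zeta)=\sum_j\chi(t_j)e^{-i\zeta\cdot X_j}\hat h_j(\zeta)+O(|\zeta|^{-3}).
\end{equation}

\medskip
\noindent\emph{Step 2. Gain of regularity.} By \eqref{eq:Fhat}, $|\widehat F|\lesssim\langle\zeta\rangle^{-2}$. So
\[
\big\|\langle\zeta\rangle^{3/2}\Lambda^{-1}\widehat F\big\|_{L^2}^2\lesssim\int\frac{d\tau}{\langle\tau\rangle}\int\frac{d\xi}{1+\xi^2+|\tau|}<\infty .
\]
Apply \eqref{eq:gain} to \eqref{eq:cut} with $j=m$, using \eqref{eq:source} and the fact that $\nabla^2\tilde W(\phi)$ is $C^2$. We find that $u\in H^s_\loc$ implies $u\in H^{s+1/2}_\loc$ for $s=\frac12$ and $s=1$. Thus $u\in H^{3/2}_\loc$.

\medskip
\noindent\emph{Step 3. Restriction to the characteristic curve.} Now \eqref{eq:cut} and \eqref{eq:source} give the hypotheses of the second part of Lemma \ref{lem:P}, so \eqref{eq:shell} holds for $F$. By homogeneity, $\hat h_j(\tau,\sqrt\tau)=\tau^{-2}\big(\hat h_j(1,0)+O(\tau^{-1/2})\big)$. It follows that
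\[
\int_1^\infty\Big|\sum_j\chi(t_j)\,\hat h_j(1,0)\,e^{-i(\tau t_j+\sqrt\tau x_j)}\Big|^2\frac{d\tau}\tau<\infty .
\]
Expand the square and integrate over $[1,T]$. The cross terms stay bounded as $T\to\infty$, because the $X_j$ are distinct. The diagonal terms equal $\log T\sum_j|\chi(t_j)\hat h_j(1,0)|^2$. Since $\chi$ is arbitrary, $\hat h_j(1,0)=0$ for every $j$. This means that $\beta(\phi(X_j))=0$.
\end{proof}

\subsection{Solutions of rank one}
Wherever $\partial_x\phi\neq0$, define the local speed
\[
c=-\frac{\partial_t\phi\cdot\partial_x\phi}{|\partial_x\phi|^2}.
\]
If $\partial_t\phi\wedge\partial_x\phi=0$, then $\partial_t\phi+c\,\partial_x\phi=0$.

\begin{prop}\label{prop:rank}
Let $b\in\R$, $\tilde W=W+\epsilon\beta(y)(y_1-b)_+^{m+1}$ and $\phi\in\K_l(\tilde W)$. Let $X_0\in\Sigma$ be a point at which $\phi_1=b$ and $\partial_x\phi_1\,\partial_x\phi_2\neq0$. Assume that $\beta=1$ near $\phi(X_0)$, and that $\partial_t\phi\wedge\partial_x\phi=0$ near $X_0$. Then:
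\begin{enumerate}[(a)]
\item $\partial_xc(X_0)=0$;
\item if $\partial_xc=0$ in a neighborhood of $X_0$, then $\partial_tc(X_0)=0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\theta=\phi_2$ and $\theta_0=\theta(X_0)$. By the rank condition, $\phi=\gamma(\theta)$ near $X_0$, for a curve $\gamma$ that does not depend on time. Let $\Gamma=\gamma_1$, so that $\Gamma(\theta_0)=b$ and $\Gamma'(\theta_0)\neq0$. All function spaces below are local and one-dimensional.

By \eqref{eq:reg}, for almost every $t$ one has $\partial_t^j\phi(t)\in H^{m-j}$ for $j=0,1,2$. Fix such a $t$. The equation gives $\partial_x^4\phi(t)\in H^{m-2}$. Hence $\phi(t)\in H^{m+2}$ and $\gamma\in H^{m+2}$.

Take the first component of \eqref{eq:main} and subtract $\Gamma'(\theta)$ times the second. The derivatives of $\theta$ of highest order cancel:
\begin{align*}
\partial_t^2\phi_1-\Gamma'\partial_t^2\theta&=\Gamma''\theta_t^2,\\
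\partial_x^4\phi_1-\Gamma'\partial_x^4\theta&=\Gamma^{(4)}\theta_x^4+6\Gamma'''\theta_x^2\theta_{xx}+\Gamma''(4\theta_x\theta_{xxx}+3\theta_{xx}^2).
\end{align*}
Every term on the right is in $H^{m-1}$, except possibly $\Gamma^{(4)}\theta_x^4$. Modulo $H^{m-1}$, the second component of $\partial_x^2\nabla\tilde W(\phi)$ vanishes, and the first equals
\[
f(\theta)\,\theta_x^2,\qquad f=\epsilon(m+1)m(m-1)(\Gamma-b)_+^{m-2}\,(\Gamma')^2 .
\]
Use $\theta$ as the space variable, and write $\theta_x=p(t,\theta)$, where $p(t,\cdot)\in H^{m+1}$ does not vanish. We have shown that
\[
\Gamma^{(4)}-\frac f{p(t,\cdot)^2}\in H^{m-1}\subset C^{m-2}.
\]
The derivatives of $f$ of order less than $m-2$ vanish at $\theta_0$, and $f^{(m-2)}$ has a nonzero jump there. So the jumps at $\theta_0$ satisfy
\begin{equation}\label{eq:jump}
\big[\Gamma^{(m+2)}\big]=\frac{[f^{(m-2)}]}{p(t,\theta_0)^2}\neq0 .
\end{equation}
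Neither $\Gamma$ nor $f$ depends on $t$. By continuity, $\theta_x$ is therefore constant along the level line $\{\theta=\theta_0\}$. Differentiating $\theta_t+c\theta_x=0$ in $x$ gives $(\partial_t+c\partial_x)\theta_x=-\theta_x\,\partial_xc$. This proves (a).

For (b), we have $c=c(t)$ near $X_0$. So $\phi=Q(x-\rho(t))$ with $\rho'=c$, and \eqref{eq:main} says that $c^2Q''-c'Q'$ is independent of $t$. Hence so is $c(t)^2\,Q''\wedge Q'$. By \eqref{eq:jump}, $\Gamma$ is not affine in any neighborhood of $\theta_0$, so $Q''\wedge Q'\not\equiv0$. Therefore $c$ is locally constant.
\end{proof}

\section{Generic rigidity}\label{sec:rig}

\subsection{Persistence of solutions}
For $\phi\in\K_l(W)$, put $\Omega(\phi)=\{X\in\Sigma:\ d(\phi(X))>\eta\}$. For $W$ of class $C^8$, define
\begin{align*}
\K^0_l(W)&=\K_l(W),\\
\K^1_l(W)&=\{\phi\in\K^0_l(W):\ \partial_t\phi\wedge\partial_x\phi=0\text{ in }\Omega(\phi)\},\\
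\K^2_l(W)&=\{\phi\in\K^1_l(W):\ \partial_xc=0\text{ in }\Omega(\phi)\cap\{\partial_x\phi\neq0\}\}.
\end{align*}
These sets have the following closure property. Suppose that $\|W_k-W\|_{C^8(\R^n)}\to0$ and $\phi_k\in\K^i_l(W_k)$. By Lemmas \ref{lem:comp} and \ref{lem:int}, a subsequence converges locally uniformly on $\R^2$, and in $C^2_\loc(\Sigma)$, to an element of $\K^i_l(W)$.

\begin{lem}\label{lem:fort}
There is a dense $G_\delta$ set of $W\in\W_\eta$ with the following property. Let $\phi\in\K^i_l(W)$, let $\Sigma'\subset\Sigma$ be compact, and let $\delta>0$. Then there is $r\geq8$ such that, for every $G\in C^r_c(\{d>\eta\})$ and all sufficiently small $\epsilon>0$, some $\tilde\phi\in\K^i_l(W+\epsilon G)$ satisfies $\|\tilde\phi-\phi\|_{C^2(\Sigma')}\leq\delta$.
\end{lem}

\begin{proof}
Let $B$ range over the closed balls of $C(\R^2,\R^n)$ with rational radii and centers in a countable dense set. By the closure property, each set
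\[
\mathcal A_{i,l,B}=\{W\in\W_\eta:\ \K^i_l(W)\cap B\neq\emptyset\}
\]
is closed, so its boundary is closed and nowhere dense. Take $W$ outside all these countably many boundaries.

Given $\phi$, choose $B\ni\phi$ so small that every element of $\K_l(W+G)\cap B$ is $\delta$-close to $\phi$ in $C^2(\Sigma')$, whenever $\|G\|_{C^8}$ is small. This is possible by Lemma \ref{lem:int} and interpolation. Now $W$ is an interior point of $\mathcal A_{i,l,B}$. So there are $r\geq8$ and $\epsilon_0>0$ such that $\K^i_l(W+G)\cap B\neq\emptyset$ for all $G\in C_c^\infty(\{d>\eta\})$ with $\|G\|_{C^r}<\epsilon_0$. By mollification and the closure property, the same is true for $G\in C^r_c(\{d>\eta\})$ with $\|G\|_{C^r}<\epsilon_0$.
\end{proof}

\subsection{Classification}

\begin{prop}\label{prop:class}
Let $n\geq2$ and let $W$ be as in Lemma \ref{lem:fort}. Every $\phi\in\K_l(W)$ with $\Omega(\phi)\neq\emptyset$ is a traveling wave.
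\end{prop}

\begin{proof}
By Lemma \ref{lem:int}, $\phi$ is smooth in $\Sigma$. In each use of Lemma \ref{lem:fort} below, we choose $\delta$ first, then an even $m\geq r$, and then $\epsilon$. The perturbations of Section \ref{sec:sing} are of class $C^m$, so they are admissible.

\medskip
\noindent\emph{Step 1: $\phi\in\K^1_l(W)$.} Suppose that $\phi$ has rank two at $X_0\in\Omega(\phi)$. Order the coordinates so that $\pi\phi$ has an invertible differential at $X_0$. Take an open interval $J$ with $\bar J\subset(-1,1)$ and $X_0\in J\times\R$. By Sard's theorem, after moving $X_0$ slightly, $b=\pi\phi(X_0)$ is a regular value of $\pi\phi$ on $\Sigma'=\bar J\times[-l,l]$. Take $\beta$ equal to $1$ near $\phi(X_0)$.

If $\tilde\phi$ is close enough to $\phi$ in $C^2(\Sigma')$, then $b$ is a regular value of $\pi\tilde\phi$ on $\Sigma'$, and it is attained at a point of $J\times\R$ where $\beta(\tilde\phi)=1$. Lemma \ref{lem:fort}, with $i=0$ and $G=\beta|\pi y-b|^{m+1}$, provides such a $\tilde\phi$ in $\K_l(W+\epsilon G)$. This contradicts Proposition \ref{prop:point}.

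\medskip
\noindent\emph{Step 2: $\phi\in\K^2_l(W)$.} Let $X_0\in\Omega(\phi)$ with $\partial_x\phi(X_0)\neq0$. Rotate the coordinates so that $\partial_x\phi_1\,\partial_x\phi_2\neq0$ at $X_0$. Put $b=\phi_1(X_0)$, and take $\beta$ equal to $1$ near $\phi(X_0)$.

Lemma \ref{lem:fort}, with $i=1$ and $G=\beta(y_1-b)_+^{m+1}$, gives solutions $\tilde\phi\in\K^1_l(W+\epsilon G)$ arbitrarily close to $\phi$ in $C^2$ near $X_0$. They satisfy $\tilde\phi_1=b$ at points $\tilde X$ arbitrarily close to $X_0$. By Proposition \ref{prop:rank}(a), their local speeds satisfy $\partial_x\tilde c(\tilde X)=0$. In the limit, $\partial_xc(X_0)=0$.

\medskip
\noindent\emph{Step 3: conclusion.} Repeating Step 2 with $i=2$ and Proposition \ref{prop:rank}(b) gives $\partial_tc(X_0)=0$. So $c$ is locally constant on $\Omega(\phi)\cap\{\partial_x\phi\neq0\}$. This open set is not empty, because $d(\phi)\to0$ as $|x|\to\infty$.

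Hence, for some constant $c$, the function $u=\partial_t\phi+c\,\partial_x\phi$ vanishes on a rectangle $J\times I$. It solves $Pu=\partial_x^2(\nabla^2W(\phi)u)$, so Lemma \ref{lem:uc} gives $u=0$ on $J\times\R$. Thus $\phi$ is a traveling wave for $t\in J$. By Lemma \ref{lem:wp}, it is one for all times.
\end{proof}

\begin{prop}\label{prop:rigid}
Let $n\geq2$. Every $W$ as in Lemma \ref{lem:fort} is rigid.
\end{prop}

\begin{proof}
Let $\nu$ be stationary. By Propositions \ref{prop:ae} and \ref{prop:class}, almost every $\phi$ with $d(\phi(0,0))>\eta$ is a traveling wave. Using translations by rational vectors, the same holds for almost every $\phi$ outside the invariant set
\[
B=\{\phi:\ d(\phi)\leq\eta\text{ on }\R^2\}.
\]
For $\phi\in B$ one has $\mathcal N=0$, so $u_\pm(t)=e^{\pm it\omega(D)}u_\pm(0)$ with $u_\pm(0)\in H^1$. Since $\omega''(\xi)\neq0$ for $\xi\neq0$, stationary phase and density give $\|d(\phi(t))\|_{L^\infty}\to0$ as $|t|\to\infty$.

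Use \eqref{eq:mtp} with this $B$, any $\delta>0$ and $Y=\R$. The right-hand side tends to zero as $s\to\infty$. By \eqref{eq:e}, the inner integral on the left is at least $C^{-1}\E[\bd\phi]$, which is positive and independent of $s$. So $\nu(B\cap\{d(\phi(0,0))>\delta\})=0$ for all $\delta>0$. By invariance, $\nu(B)=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:unif}}\label{sec:end}

By Proposition \ref{prop:Gdelta}, $\G$ is a $G_\delta$ subset of $\W$, so $\G\cap\W_\eta$ is a $G_\delta$ subset of $\W_\eta$. The latter is dense in $\W_\eta$ by Proposition \ref{prop:rigid}. Since $\bigcup_\eta\W_\eta$ is dense in $\W$, so is $\G$. From now on $W\in\G$, and $\bd Q$ ranges over the traveling waves of energy at most $E$.

\begin{proof}[Proof of Theorem \ref{thm:unif} and Corollary \ref{cor:breather}]
For the theorem, apply Proposition \ref{prop:avg} to $g(\phi)=\inf_{\bd Q}\|\phi(0)-Q\|_{L^\infty(-R,R)}$.

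For the corollary, let $g$ be the distance to the closed set of traveling waves in $\Sol(W,E)$. Then $t\mapsto\sup_xg(\phi^{t,x})$ is continuous and periodic, and its mean is zero by Proposition \ref{prop:avg}. So it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E=\E[\bd\phi]$.

\medskip
\noindent\emph{Step 1. The set of times.} For integers $l\geq1$, put
\[
\Delta_l(t)=\sup_{x:\ d(\phi(t,x))\geq1/l}\ \inf_{\bd Q}\|\bd\phi(t,\cdot+x)-\bd Q\|_{H^1(-l,l)\times L^2(-l,l)},
\]
with $\sup\emptyset=0$. On $\Sol(W,E)$, define
\[
g_l(\phi)=\int_0^1\inf_{\bd Q}\|\bd\phi(s)-\bd Q\|_{H^1(-l-1,l+1)\times L^2(-l-1,l+1)}\,ds .
\]
This function vanishes on traveling waves, and it is continuous by the strong convergence in Lemma \ref{lem:comp}.

By \eqref{eq:e} and \eqref{eq:holder}, the set of $x$ such that $d(\phi(s,x))\geq1/l$ for some $s\in[t,t+1]$ is covered by at most $C(l,E)$ unit intervals. Therefore
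\[
\int_t^{t+1}\Delta_l(s)\,ds\leq C(l,E)\sup_xg_l(\phi^{t,x}).
\]
By Proposition \ref{prop:avg}, the time averages of each $\Delta_l$ tend to zero, and so do those of $\sum_l2^{-l}\min(1,\Delta_l)$. A bounded nonnegative function with vanishing averages tends to zero along a set of density one. Call this set $\mathcal T$.

\medskip
\noindent\emph{Step 2. Local limits.} Let $t_k\to\infty$ in $\mathcal T$, and let $x_k$ satisfy $\inf_kd(\phi(t_k,x_k))>0$. Then $\Delta_l(t_k)\to0$ for all $l$, and the profiles of traveling waves form a compact set. So a subsequence of $\bd\phi(t_k,\cdot+x_k)$ converges in $H^1_\loc\times L^2_\loc$ to a nonconstant traveling wave $\bd Q$. Its energy satisfies
\begin{equation}\label{eq:lower}
\E[\bd Q]\geq\int\sqrt{2W(Q)}\,|Q'|\gtrsim d(Q(0))^2 .
\end{equation}

\medskip
\noindent\emph{Step 3. Extraction of the waves.} Suppose that $x_{1,k},\dots,x_{J,k}$ have been chosen, with $J\geq0$. Set
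\[
\delta_J=\lim_{R\to\infty}\limsup_{k\to\infty}\ \sup\big\{d(\phi(t_k,x)):\ |x-x_{j,k}|\geq R\text{ for all }j\leq J\big\}.
\]
If $\delta_J=0$, stop and put $N=J$. Otherwise pass to a subsequence and choose $x_{J+1,k}$, diverging from the previous positions, with $d(\phi(t_k,x_{J+1,k}))\geq\delta_J/2$. Step 2 provides $\bd Q_{J+1}$. If the process does not stop, take a diagonal subsequence.

This gives (ii), and (i) follows because the energy density is nonnegative. By (i) and \eqref{eq:lower}, $\delta_J\to0$ if $N=\infty$.

Finally, let $J$ be such that $\delta_J$ is small, and remove from the line large windows around $x_{1,k},\dots,x_{J,k}$. On each remaining interval, $\phi(t_k)$ stays within $\delta_J+o(1)$ of a single vacuum, where $o(1)$ tends to zero as $k\to\infty$ and then the windows grow. This vacuum is the corresponding limit of each adjacent wave, and it equals $a$ on the leftmost interval. The sum in (iii) therefore telescopes, and the $\limsup$ there is at most $\delta_J$. This proves (iii).
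\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:wp}}\label{app:wp}

Let $\phi_*$ be a mollification of $\phi(0)$ at unit scale. The norms $\|\phi(0)-\phi_*\|_{H^1}$, $\|\partial_x\phi_*\|_{H^2}$ and $\|d(\phi_*)\|_{L^2}$ are bounded in terms of the energy. For $u=\phi-\phi_*$, the system becomes
\[
\partial_tu=\partial_xv,\qquad\partial_tv=\partial_x(-\partial_x^2u+u)+\partial_xF(u),\qquad F(u)=\nabla W(\phi_*+u)-u-\partial_x^2\phi_* .
\]
The linear part generates a unitary group on both $H^1\times L^2$ and $L^2\times H^{-1}$. On balls of $H^1$, the map $F$ is bounded with values in $H^1$, and Lipschitz for the $L^2$ norm.

Apply the contraction principle in a ball of $L^\infty_t(H^1\times L^2)$, with the metric of $L^\infty_t(L^2\times H^{-1})$. This gives a solution on a time interval whose length depends only on the energy. It is continuous in $H^1\times L^2$ by Duhamel's formula.

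Any distributional solution of bounded energy has $u$ locally bounded in $H^1$, because $\partial_tu$ is bounded in $H^{-1}$ and $\partial_xu$ in $L^2$. The Lipschitz bound therefore gives uniqueness. Finally, with $Z$ as in the proof of Lemma \ref{lem:comp}, mollification justifies
\[
\frac{d}{dt}\,\frac12\|Z\|_{L^2}^2=\int v\cdot\nabla^2W(\phi)\partial_x\phi=-\frac d{dt}\int W(\phi).
\]
So the energy is conserved and the solution is global.

\section{Proof of Lemma \ref{lem:uc}}\label{app:uc}

By translation and reflection, it suffices to assume that $0\in J\cap I$ and to show that $u(0,x)=0$ for $x>0$. Fix $x_1>2$ and put $\psi=(x-x_1)^2-\mu t^2$. Choose $\mu$ so large that $\{\psi\geq2,\ 0\leq x\leq x_1\}$ is a compact subset of $J\times\R$.

Let $f$ be smooth and compactly supported in $\{x\leq x_1-1\}$, and put $h=e^{\lambda\psi}f$. Split the operator $e^{\lambda\psi}(i\partial_t\pm\partial_x^2)e^{-\lambda\psi}$ into its symmetric and antisymmetric parts. Computing their commutator gives
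\[
\big\|e^{\lambda\psi}(i\partial_t\pm\partial_x^2)f\big\|^2\geq8\lambda\|\partial_xh\|^2+\iint\big(32\lambda^3(x-x_1)^2-2\lambda\mu\big)|h|^2,
\]
with norms in $L^2(\R^2)$. For large $\lambda$, the right-hand side controls $\lambda\|e^{\lambda\psi}\partial_xf\|^2+\lambda^3\|e^{\lambda\psi}f\|^2$.

Now $P=-(i\partial_t+\partial_x^2)(i\partial_t-\partial_x^2)$, and the two factors commute. Applying the estimate to $(i\partial_t\mp\partial_x^2)f$, and then to $f$, yields
\[
\lambda^3\sum_{j=0}^2\big\|e^{\lambda\psi}\partial_x^jf\big\|^2\lesssim\big\|e^{\lambda\psi}Pf\big\|^2 .
\]
Take $f=\chi(\psi)u$ for $0\leq x\leq x_1$, and $f=0$ elsewhere, where $\chi=0$ on $(-\infty,3]$ and $\chi=1$ on $[4,\infty)$. This function is smooth, because $u$ vanishes near $x=0$. It satisfies
\[
|Pf|\lesssim\sum_{j\leq2}|\partial_x^jf|+\mathbf 1_{\{3\leq\psi\leq4,\ 0\leq x\leq x_1\}} .
\]
For large $\lambda$ the sum is absorbed, and $\|e^{\lambda\psi}f\|\lesssim e^{4\lambda}$. Letting $\lambda\to\infty$, we get $f=0$ where $\psi>4$. In particular $u(0,x)=0$ for $0\leq x<x_1-2$. Since $x_1$ is arbitrary, the lemma follows.

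\begin{thebibliography}{99}

\bibitem{AI} A. Alonso-Izquierdo, M. A. Gonz\'alez Le\'on, A. Gonz\'alez-Parra and J. Mart\'in-Vaquero, \emph{BPS and semi-BPS kink families in two-component scalar field theories with fourth-degree polynomial potentials}, arXiv:2603.06086.

\bibitem{BCDM} J. Bae, S. Cuccagna, D. Del Santo and M. Maeda, \emph{The asymptotic stability of the stable solitons of the generalized good Boussinesq equation}, arXiv:2610.25939.

\bibitem{BS} J. L. Bona and R. L. Sachs, \emph{Global existence of smooth solutions and stability of solitary waves for a generalized Boussinesq equation}, Comm. Math. Phys. 118 (1988), 15--29.

\bibitem{BKT} J. Bricmont, A. Kupiainen and J. Taskinen, \emph{Stability of Cahn-Hilliard fronts}, Comm. Pure Appl. Math. 52 (1999), 839--871.

\bibitem{Cha} S. Chatterjee, \emph{Invariant measures and the soliton resolution conjecture}, Comm. Pure Appl. Math. 67 (2014), 1737--1842.

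\bibitem{CLY} G. Chen, Y. Li and Z. Yang, \emph{Asymptotic stability of moving kinks with an internal mode}, arXiv:2611.13279.

\bibitem{CL} G. Chen and J. Liu, \emph{Soliton resolution for the modified KdV equation}, arXiv:1907.07115.

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig and F. Merle, \emph{Soliton resolution along a sequence of times for the focusing energy critical wave equation}, Geom. Funct. Anal. 27 (2017), 798--862.

\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Classification of radial solutions of the focusing, energy-critical wave equation}, Camb. J. Math. 1 (2013), 75--144.

\bibitem{ES} W. Eckhaus and P. Schuur, \emph{The emergence of solitons of the Korteweg-de Vries equation from arbitrary initial conditions}, Math. Methods Appl. Sci. 5 (1983), 97--116.

\bibitem{Fort} M. K. Fort, \emph{Points of continuity of semi-continuous functions}, Publ. Math. Debrecen 2 (1951), 100--102.

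\bibitem{GGM} L. Gassot, P. G\'erard and P. D. Miller, \emph{A proof of the soliton resolution conjecture for the Benjamin-Ono equation}, arXiv:2601.10488.

\bibitem{Hor} L. H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, 1983.

\bibitem{Isa} V. Isakov, \emph{Carleman type estimates in an anisotropic case and applications}, J. Differential Equations 105 (1993), 217--238.

\bibitem{JL} J. Jendrej and A. Lawrie, \emph{Soliton resolution for energy-critical wave maps in the equivariant case}, J. Amer. Math. Soc. 38 (2025).

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991), 33--69.

\bibitem{KK} A. I. Komech and E. A. Kopylova, \emph{Attractors of nonlinear Hamiltonian partial differential equations}, Russian Math. Surveys 75 (2020), 1--87.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Kink dynamics in the $\phi^4$ model: asymptotic stability for odd perturbations in the energy space}, J. Amer. Math. Soc. 30 (2017), 769--798.

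\bibitem{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz and H. Van Den Bosch, \emph{A sufficient condition for asymptotic stability of kinks in general (1+1)-scalar field models}, Ann. PDE 7 (2021).

\bibitem{Lin} F. Linares, \emph{Global existence of small solutions for a generalized Boussinesq equation}, J. Differential Equations 106 (1993), 257--293.

\bibitem{LP} R. Lyons and Y. Peres, \emph{Probability on trees and networks}, Cambridge University Press, 2016.

\bibitem{Mau} C. Maul\'en, \emph{Asymptotic stability manifolds for solitons in the generalized good Boussinesq equation}, J. Math. Pures Appl. 177 (2023), 260--328.

\bibitem{MM} C. Maul\'en and C. Mu\~noz, \emph{Asymptotic stability of the fourth order $\phi^4$ kink for general perturbations in the energy space}, arXiv preprint, May 2023.

\bibitem{MM2} C. Maul\'en and C. Mu\~noz, \emph{On asymptotic stability of stable good Boussinesq solitary waves}, arXiv:2501.13649.

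\bibitem{RS} T. Runst and W. Sickel, \emph{Sobolev spaces of fractional order, Nemytskij operators, and nonlinear partial differential equations}, de Gruyter, 1996.

\bibitem{Sig} I. M. Sigal, \emph{Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993), 297--320.

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999), 9--74.

\bibitem{Tao} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007), 1--53.

\end{thebibliography}
\end{document}
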